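\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\dist}{\operatorname{dist}}

\title{The PI-exponent of every Lie algebra exists}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Repov\v s and Zaicev proved that, in characteristic zero, an extension of a nilpotent Lie algebra by a finite-dimensional semisimple one has a PI-exponent, and that it is an integer. We prove that $\lim c_n(L)^{1/n}$ exists in $[0,\infty]$ for every Lie algebra $L$ of characteristic zero, and we express it through the entropy of the limit shapes of the cocharacter. The limit is an integer for every extension of a nilpotent algebra by a reductive one, even if the reductive algebra has an infinite-dimensional centre. The same method shows that every finite-dimensional nonassociative algebra has a PI-exponent.
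\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a field of characteristic zero and $A$ an $F$-algebra. Let $P_n(A)$ be the space of multilinear polynomials in $x_1,\dots,x_n$ modulo the identities of $A$, and put $c_n(A)=\dim P_n(A)$. The \emph{PI-exponent} of $A$ is
\[
\exp(A)=\lim_{n\to\infty}c_n(A)^{1/n},
\]
provided that the limit exists.

\subsection*{Previous results}
For associative PI-algebras the exponent exists and is an integer, by Giambruno and Zaicev \cite{GZ99}. The same conclusion is known for a Lie algebra $L$ in each of these cases:
\begin{itemize}
\item $L$ is finite-dimensional (Zaicev \cite{Z02});
\item $[L,L]$ is nilpotent (Mishchenko and Petrogradsky \cite{MP});
\item $L$ has a nilpotent ideal with finite-dimensional semisimple quotient (the main theorem of Repov\v s and Zaicev \cite{RZ}).
\end{itemize}
It is also known for some other families, such as affine Kac--Moody algebras \cite{Z97}.

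Integrality fails in general. Zaicev and Mishchenko \cite{ZM} constructed a Lie algebra with a nilpotent ideal of finite codimension for which all limit points of $c_n^{1/n}$ lie strictly between $3$ and $4$. That the limit exists in this example was proved later \cite{VZM}. Further fractional exponents appear in \cite{M11,MMV}.

For general nonassociative algebras the limit need not exist, even if $c_n$ is exponentially bounded \cite{Z14,RZ20}. It does exist for finite-dimensional simple algebras \cite{GZ12}. In \cite{RZ20}, finite-dimensional algebras and special Lie algebras are proposed as classes in which it might always exist. To my knowledge both questions have remained open, as has the existence question for Lie algebras with a nilpotent ideal of finite codimension.

\subsection*{New results}
Let $V_\lambda$ be the irreducible module of the symmetric group indexed by $\lambda\vdash n$. Write $d_\lambda$ for its dimension and $m_\lambda$ for its multiplicity in $P_n(A)$. Put
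\[
\Lambda_n(A)=\{\lambda\vdash n: m_\lambda>0\},\qquad \Lambda(A)=\bigcup_n\Lambda_n(A).
\]

A \emph{shape} is a point of the Thoma simplex, that is, a pair $\omega=(\alpha,\beta)$ of nonincreasing sequences of nonnegative reals with $\sum_i(\alpha_i+\beta_i)\le1$. A sequence of partitions $\lambda$ \emph{converges} to $\omega$ if $|\lambda|\to\infty$ and, for each $i$,
\[
\lambda_i/|\lambda|\to\alpha_i,\qquad \lambda'_i/|\lambda|\to\beta_i .
\]
Here $\lambda'$ is the conjugate partition. Every sequence with $|\lambda|\to\infty$ has a convergent subsequence. Let $\Omega(A)$ be the set of limits of sequences in $\Lambda(A)$. With $\eta(t)=-t\log t$ and $\eta(0)=0$, define
\[
H(\omega)=\begin{cases}\sum_i\bigl(\eta(\alpha_i)+\eta(\beta_i)\bigr)&\text{if }\sum_i(\alpha_i+\beta_i)=1,\\ \infty&\text{otherwise.}\end{cases}
\]

The first theorem removes all hypotheses from the existence statement of \cite{RZ}.

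\begin{theorem}\label{A}
For every Lie algebra $L$ over $F$, the limit $\exp(L)$ exists in $[0,\infty]$. If $L$ is not nilpotent, then:
\begin{enumerate}
\item[(a)] every $\omega\in\Omega(L)$ is the limit of a sequence $\lambda^{(n)}\in\Lambda_n(L)$ defined for all $n\geq 1$;
\item[(b)] $\exp(L)=\max_{\omega\in\Omega(L)}e^{H(\omega)}$;
\item[(c)] $\exp(L)$ is finite if and only if $(0,0)\notin\Omega(L)$, and in that case the colength $\sum_{\lambda\vdash n}m_\lambda$ is $e^{o(n)}$.
\end{enumerate}
\end{theorem}

In particular, every Lie algebra with exponentially bounded codimensions has a finite PI-exponent. The second theorem extends the integrality statement of \cite{RZ}.

\begin{theorem}\label{B}
Suppose that a Lie algebra $L$ has a nilpotent ideal $N$ such that $L/N=\mathfrak s\oplus\mathfrak a$ is the direct sum of a finite-dimensional semisimple ideal $\mathfrak s$ and an abelian ideal $\mathfrak a$ of arbitrary dimension. Then $\exp(L)$ is an integer.
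\end{theorem}

The case $\mathfrak a=0$ is the theorem of \cite{RZ}, and the case $\mathfrak s=0$ is that of \cite{MP}. The theorem of \cite{Z02} is obtained by taking $N=[L,\operatorname{rad}L]$. By the example in \cite{ZM}, one cannot allow an arbitrary finite-dimensional quotient.

\begin{theorem}\label{C}
Every finite-dimensional algebra $A$ over $F$, not necessarily associative, has a PI-exponent. If $A$ is not nilpotent, statements \textup{(a)} and \textup{(b)} hold for $A$.
\end{theorem}

\subsection*{Method}
Lower bounds for codimensions are usually obtained by building long non-identities from short ones, using structure theory. We go in the opposite direction. From a non-identity of very high degree we extract, by random sampling, non-identities of smaller degrees and almost the same shape (Section~\ref{s:descent}). This gives (a). A counting argument then shows that $m_\lambda d_\lambda$ is governed by the entropy of the shape (Section~\ref{s:entropy}). Both steps use a normal form for Lie monomials, which is a variant of Lazard elimination (Section~\ref{s:combs}).

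For diagrams of bounded height, $e^H$ is the usual function for estimating $d_\lambda$ in this subject; see for example \cite{GZ12}. Besides standard representation theory of symmetric groups \cite{JK}, we use two published results. They are a theorem of Vershik and Kerov and, for Theorem~\ref{B} only, a theorem of Razmyslov. Both are stated below.

\section{Partitions}

We identify variables with their indices and write $[n]=\{1,\dots,n\}$. For $S\subseteq[n]$ and $\mu\vdash|S|$, let $E^S_\mu$ be the central idempotent of $\mathbb Q\Sym(S)$ belonging to $V_\mu$. Put $E_\lambda=E^{[n]}_\lambda$. Idempotents attached to nested sets commute. By the branching rule, $E^S_\mu V_\lambda\ne0$ if and only if $\mu\subseteq\lambda$. Consequently
\begin{equation}\label{branch}
E^S_\mu P_n(A)\neq0\quad\Longrightarrow\quad \mu\subseteq\nu\text{ for some }\nu\in\Lambda_n(A).
\end{equation}
Let $\dist(\mu,\nu)$ be the number of boxes in the symmetric difference of two diagrams.

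\subsection{Cycle sums}
For $r\ge1$, let $K_r(S)$ be the sum of the cycles $(a_1\,\dots\,a_r)$ over all ordered $r$-tuples of distinct elements of $S$. It is central in $\mathbb Q\Sym(S)$, so it acts on $V_\mu$ by a scalar $k_r(\mu)$. We have $k_1(\mu)=|\mu|$ and $|k_r(\mu)|\le|\mu|^r$. Moreover,
\begin{equation}\label{lip}
|k_r(\mu)-k_r(\nu)|\le r\dist(\mu,\nu)\max(|\mu|,|\nu|)^{r-1}.
\end{equation}
Indeed, if $\mu\subseteq\nu$, then $k_r(\nu)-k_r(\mu)$ is an eigenvalue on $V_\nu$ of $K_r([|\nu|])-K_r([|\mu|])$. This element is a sum of at most $r(|\nu|-|\mu|)|\nu|^{r-1}$ permutations. The general case follows by passing through $\mu\cap\nu$.

Put $z_r(\mu)=k_r(\mu)/|\mu|^r$. Up to a factor tending to $1$ as $|\mu|\to\infty$, this is the normalized character of $V_\mu$ at an $r$-cycle. The theorem of Vershik and Kerov \cite{VK} says that, for a sequence of partitions with $|\lambda|\to\infty$,
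\begin{equation}\label{vk}
\lambda\to\omega\quad\Longleftrightarrow\quad z_r(\lambda)\to p_r(\omega):=\sum_i\alpha_i^r+(-1)^{r-1}\sum_i\beta_i^r\quad\text{for all }r\ge2 .
\end{equation}

\begin{lemma}[Sampling]\label{sample}
Let $\lambda\vdash n$, and let $v=E_\lambda v$ be a nonzero vector in an $F\Sym([n])$-module. Let $[n]$ be divided into blocks of size at most $b$. Let $0<p<1$ and let $R$ be a positive integer. Then there are a union $S$ of blocks and a partition $\mu\vdash|S|$ such that $E^S_\mu v\ne0$ and
\[
|k_r(\mu)-p^rk_r(\lambda)|\le n^r\sqrt{2R^3b/n}\qquad(1\le r\le R).
\]
\end{lemma}

\begin{proof}
First consider the real orthogonal representation $V_\lambda$. Form $S$ by taking each block independently with probability $p$. Put
\[
D_r(S)=n^{-r}\bigl(K_r(S)-p^rK_r([n])\bigr)
=n^{-r}\sum_{\mathbf a}(\mathbf 1_{\mathbf a\subseteq S}-p^r)\,(a_1\,\dots\,a_r),
\]
where $\mathbf a$ runs over the $r$-tuples of distinct elements of $[n]$.

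Expand $D_r(S)^2$ as a sum over pairs $\mathbf a,\mathbf a'$. If the $2r$ entries of a pair lie in $2r$ different blocks, its term has expectation zero. There are at most $\binom{2r}{2}bn^{2r-1}$ other pairs, and each of their terms has operator norm at most $n^{-2r}$. Hence
\[
\Bigl\|\,\mathbb E\sum_{r\le R}D_r(S)^2\Bigr\|\le 2R^3b/n .
\]
For a unit vector $w$ we have $\sum_\mu\|E^S_\mu w\|^2=1$ and
\[
\Bigl\langle\sum_{r\le R}D_r(S)^2w,w\Bigr\rangle
=\sum_{\mu\vdash|S|}\|E^S_\mu w\|^2\sum_{r\le R}n^{-2r}\bigl(k_r(\mu)-p^rk_r(\lambda)\bigr)^2 .
\]
Therefore $E^S_\mu w\ne0$ for some pair $(S,\mu)$ satisfying the required inequalities.

Thus the idempotents of the pairs satisfying those inequalities have zero common kernel on the real module $V_\lambda$. The module and the idempotents are defined over $\mathbb Q$. So the common kernel is also zero over $F$, and it is zero on any direct sum of copies of $V_\lambda$.
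\end{proof}

\subsection{Dimensions}\label{s:strip}
Let $\bar\lambda$ be obtained from $\lambda\vdash n$ by deleting the first row or the first column, of length $a$. Then
\begin{equation}\label{hook}
(ea)^{-n/a}\binom na d_{\bar\lambda}\le d_\lambda\le\binom na d_{\bar\lambda}.
\end{equation}
By conjugation it suffices to treat a row. The hook formula gives
\[
d_\lambda=\binom na d_{\bar\lambda}\prod_{j=1}^a\Bigl(1+\frac{\lambda'_j-1}{a-j+1}\Bigr)^{-1}.
\]
The sequence $\lambda'_j-1$ is nonincreasing and $1/(a-j+1)$ is increasing. By Chebyshev's sum inequality, the sum of their products is at most $\frac na(1+\log a)$. This proves \eqref{hook}.

Now let $\lambda\to\omega$ and write $n=|\lambda|$. Merge the positive terms of $\alpha$ and $\beta$ into one list $\theta_1\ge\theta_2\ge\cdots$, which may be finite or empty. We \emph{strip} $\lambda$ as follows. At step $i$, delete the current first row if $\theta_i$ comes from $\alpha$, and the current first column if it comes from $\beta$. Let $n_i$ be the number of boxes deleted at step $i$. Then $n_i/n\to\theta_i$ for each fixed $i$.

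\begin{lemma}\label{lower}
If $\lambda\to\omega$, then $\liminf n^{-1}\log d_\lambda\ge H(\omega)$.
\end{lemma}

\begin{proof}
Fix $s$, and let $\kappa\vdash y$ be the diagram left after $s$ steps. By \eqref{hook},
\[
d_\lambda=\binom{n}{n_1,\dots,n_s,y}d_\kappa\,e^{o(n)}.
\]
By Stirling's formula the lower limit is at least $\sum_{i\le s}\eta(\theta_i)$. This settles the case $\sum\theta_i=1$.

Suppose that $\gamma=1-\sum\theta_i>0$. Take $0<\varepsilon<\gamma/(4e)$, and choose $s$ so that every $\theta_i$ with $i>s$ is less than $\varepsilon$. For large $n$ we have $y\ge\gamma n/2$, and all hooks of $\kappa$ have length at most $2\varepsilon n$. Hence
\[
d_\lambda\ge d_\kappa\ge \frac{y!}{(2\varepsilon n)^y}\ge\Bigl(\frac{\gamma}{4e\varepsilon}\Bigr)^{\gamma n/2}.
\]
Letting $\varepsilon\to0$ shows that the lower limit is infinite.
\end{proof}

\section{A normal form for Lie monomials}\label{s:combs}

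Let $P_n$ be the multilinear part of the free Lie algebra on $x_1,\dots,x_n$. We regard monomials as bracketed words, so that submonomials make sense. Long brackets are left-normed.

Fix a family of nonempty subsets of $[n]$, called \emph{heavy}, which contains $[n]$ and is closed under taking supersets. A multilinear monomial is \emph{heavy} if its set of variables is heavy, and \emph{light} otherwise. A \emph{comb} is a monomial
\[
[b,a_1,\dots,a_t],\qquad t\ge0,
\]
whose \emph{base} $b$ is heavy and has no proper heavy submonomial, and whose \emph{teeth} $a_i$ are light. A \emph{comb monomial} is a monomial $f(g_1,\dots,g_r)$ of $P_n$, where $f$ is a multilinear monomial and the $g_j$ are combs. A \emph{rearrangement} of it is obtained by permuting the teeth within each $g_j$.

\begin{lemma}\label{comb}
Let $\phi$ be a nonzero linear map from $P_n$ to a vector space. There is a comb monomial $T$ such that $\phi(T)\ne0$ and $\phi(T')=\phi(T)$ for all rearrangements $T'$ of $T$.
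\end{lemma}

\begin{proof}
Call a submonomial $[u,w]$ \emph{mixed} if exactly one of $u,w$ is heavy. Among the monomials not killed by $\phi$, consider those with the fewest mixed submonomials. Among these choose $T$ for which the sum of the degrees of the mixed submonomials is least. By anticommutativity we may assume that the heavy factor comes first in each mixed submonomial.

Suppose that $T$ contains $[[u,w],a]$ with $u,w$ heavy and $a$ light. The identity
\[
[[u,w],a]=[[u,a],w]+[u,[w,a]]
\]
writes $T$ as a sum of two monomials with the same number of mixed submonomials and a smaller sum of degrees. This contradicts the choice of $T$. Hence the heavy factor of a mixed submonomial is either mixed or minimal heavy. It follows that every mixed submonomial is a comb, and that $T$ is a comb monomial.

For $u$ heavy and $a,a'$ light, we have
\[
[u,a,a']-[u,a',a]=[u,[a,a']].
\]
The right side has fewer mixed submonomials than either term on the left. So interchanging two adjacent teeth in any rearrangement of $T$ does not change the value of $\phi$.
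\end{proof}

In particular, $P_n$ is spanned by any set that contains a rearrangement of each comb monomial. Otherwise the projection onto the quotient by the span of that set would contradict the lemma.

We shall twice use the following \emph{standard choice}, for $n\geq 2$. Put $\ell=\lceil n^{1/4}\rceil$ and call a set heavy if it has at least $\ell$ elements. Then teeth have degree less than $\ell$, bases have degree in $[\ell,2\ell)$, and a comb monomial has at most $n/\ell$ combs. Call a comb \emph{long} if its degree exceeds $\ell^2$, and \emph{short} otherwise. Let $Z$ be the set of variables in the bases of the long combs. There are at most $n/\ell^2$ long combs, so
\begin{equation}\label{Z}
|Z|\le 2n/\ell .
\end{equation}

\section{Descent to smaller degrees}\label{s:descent}

We say that an algebra $A$ has \emph{property} (P) if there is a constant $h$ for which the following holds.
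\begin{quote}
For all large $n$ and all $\lambda\in\Lambda_n(A)$, there are a nonzero $v\in E_\lambda P_n(A)$ and a division of $[n]$ into blocks of size at most $hn^{1/2}$ such that, whenever $S$ is a union of blocks and $E^S_\mu v\ne0$, some $\nu\in\Lambda(A)$ satisfies $\dist(\mu,\nu)\le hn^{3/4}$.
\end{quote}

\begin{lemma}\label{LieP}
Every Lie algebra $L$ has property \textup{(P)}.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{comb}, with the standard choice, to the map $P_n\to P_n(L)$ given by $f\mapsto E_\lambda f$. Let $T$ be the resulting monomial and put $v=E_\lambda T$. As blocks take the sets of variables of the short combs, of the bases of the long combs, and of the individual teeth of the long combs. Each block has size at most $\ell^2\le4n^{1/2}$.

Let $S$ be a union of blocks with $E^S_\mu v\ne0$. Put $S'=S\setminus Z$ and choose $\kappa\vdash|S'|$ with $E^{S'}_\kappa E^S_\mu v\neq0$. Then $\kappa\subseteq\mu$. In each long comb, move the teeth outside $S$ in front of the teeth inside $S$. The resulting monomial $T'$ satisfies $E_\lambda T'=v$. The three idempotents commute, so $E^{S'}_\kappa T'$ is not an identity of $L$.

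Replace each short comb of $T'$ outside $S$ by a new variable. In each long comb, replace by a new variable the initial submonomial formed by the base and the teeth outside $S$. We obtain a multilinear monomial $T''$ in the variables of $S'$ and at most $n/\ell$ others.

The polynomial $E^{S'}_\kappa T'$ is obtained from $E^{S'}_\kappa T''$ by substitution, so the latter is not an identity. By \eqref{branch}, $\kappa\subseteq\nu$ for some $\nu\in\Lambda(L)$ with $|\nu|\le|\kappa|+n/\ell$. By \eqref{Z}, $\dist(\mu,\nu)\le3n/\ell\le3n^{3/4}$.
\end{proof}

\begin{lemma}\label{one}
Let $A$ be any algebra, $n\ge2$ and $\nu\in\Lambda_n(A)$. Then some $\rho\in\Lambda_{n-1}(A)$ satisfies $\dist(\nu,\rho)\le3$.
\end{lemma}

\begin{proof}
Choose a monomial $T$ with $E_\nu T\ne0$ in $P_n(A)$. It has a submonomial of degree two. Let $S$ be the set of the other $n-2$ variables, and choose $\mu$ with $E^S_\mu E_\nu T\ne0$. Then $\mu\subseteq\nu$, and $E^S_\mu T$ is not an identity. It remains a non-identity when the chosen submonomial is replaced by one new variable. By \eqref{branch}, $\mu\subseteq\rho$ for some $\rho\in\Lambda_{n-1}(A)$.
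\end{proof}

\begin{proposition}\label{descent}
Let $A$ have property \textup{(P)} and let $\omega\in\Omega(A)$. Then $\omega$ is the limit of a sequence $\rho^{(m)}\in\Lambda_m(A)$, $m=1,2,\dots$. Consequently
\[
\liminf_{m\to\infty}m^{-1}\log c_m(A)\ge H(\omega).
\]
\end{proposition}

\begin{proof}
All the sets $\Lambda_m(A)$ are nonempty by Lemma~\ref{one}. Fix $R$. Implied constants below depend only on $R$ and $h$.

Let $m$ be large, let $2m\le n\le4m$, and let $\lambda\in\Lambda_n(A)$. Take $v$ and the blocks from (P). Put
\[
B=h+\sqrt{2R^3h},\qquad p=m/n+Bn^{-1/4}.
\]
Then $p<1$, since $m$ is large. Lemma~\ref{sample} gives $S$ and $\mu$ with $E^S_\mu v\ne0$ and
\[
|k_r(\mu)-p^rk_r(\lambda)|\le\sqrt{2R^3h}\;n^{r-1/4}\qquad(r\le R).
\]
Property (P) gives $\nu\in\Lambda(A)$ with $\dist(\mu,\nu)\le hn^{3/4}$. The case $r=1$ shows that
\[
m\le|\nu|\le m+2Bn^{3/4}.
\]
Repeated use of Lemma~\ref{one} gives $\rho\in\Lambda_m(A)$ with $\dist(\rho,\mu)=O(n^{3/4})$. By \eqref{lip}, we have $k_r(\rho)=(m/n)^rk_r(\lambda)+O(n^{r-1/4})$. Dividing by $m^r$ gives
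\begin{equation}\label{step}
z_r(\rho)=z_r(\lambda)+O(m^{-1/4})\qquad(r\le R).
\end{equation}

Next let $n\ge2m$ be arbitrary. Choose $j\ge0$ with $2^{j+1}m\le n<2^{j+2}m$, and apply the preceding step along the degrees
\[
n,\quad 2^jm,\quad 2^{j-1}m,\quad\dots,\quad m .
\]
The errors are bounded by a geometric series. So some $\rho\in\Lambda_m(A)$ again satisfies \eqref{step}, with a constant independent of $n$.

Now keep $m$ fixed and let $\lambda\to\omega$ within $\Lambda(A)$. By \eqref{vk} and the finiteness of $\Lambda_m(A)$, some $\rho\in\Lambda_m(A)$ satisfies $z_r(\rho)=p_r(\omega)+O(m^{-1/4})$ for $2\le r\le R$. This holds for every $R$ and all $m$ sufficiently large in terms of $R$. Letting $R$ grow slowly with $m$ and using \eqref{vk} again gives the required sequence. The last assertion follows from Lemma~\ref{lower}.
\end{proof}

\section{The upper bound and the proof of Theorem \ref{A}}\label{s:entropy}

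Let $L$ be a Lie algebra and $\lambda\vdash n$. Suppose that $s$ successive deletions of a first row or a first column remove $n_1,\dots,n_s$ boxes from $\lambda$ and leave $\kappa\vdash y$. Write
\[
[n]=X_1\sqcup\dots\sqcup X_s\sqcup Y,\qquad |X_i|=n_i,\quad |Y|=y .
\]
Let $\pi$ be the product of the symmetrizers of the sets $X_i$ that correspond to rows and the antisymmetrizers of those that correspond to columns. By Pieri's rule, the $\Sym(Y)$-module $\pi V_\lambda$ contains $V_\kappa$. Together with the upper bound in \eqref{hook}, this gives
\begin{equation}\label{pieri}
m_\lambda\le\dim\pi P_n(L),\qquad
m_\lambda d_\lambda\le\binom n{n_1,\dots,n_s,y}\dim\pi P_n(L).
\end{equation}

\begin{lemma}\label{bounded}
If $(0,0)\notin\Omega(L)$, then $c_n(L)$ is exponentially bounded.
\end{lemma}

\begin{proof}
The hypothesis gives $\delta\in(0,1)$ such that $a=\max(\lambda_1,\lambda'_1)\ge\delta n$ for all $n$ and all $\lambda\in\Lambda_n(L)$. We use \eqref{pieri} with $s=1$ and $n_1=a$.

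Suppose that $a<n$. The space $P_n$ is spanned by the left-normed monomials beginning with a variable of $Y$. By the Leibniz rule, it is therefore spanned by the elements $f(g_1,\dots,g_{n-a})$ with $f\in P_{n-a}$, where $g_j$ is the $j$th variable of $Y$ bracketed successively with some variables of $X_1$. After $\pi$ is applied, such an element depends, up to sign, only on $f$ and on the degrees of the $g_j$. There are at most $2^n$ choices for these degrees. Hence
\[
\dim\pi P_n(L)\le2^nc_{n-a}(L).
\]
With the convention $c_0(L)=1$ this also holds for $a=n$, since $P_n$ is a cyclic module.

There are at most $2^n$ partitions of $n$, so $c_n(L)\le8^n\max_{r\le(1-\delta)n}c_r(L)$. By induction, $c_n(L)\le8^{n/\delta}$.
\end{proof}

\begin{proposition}\label{upper}
Suppose that $C\ge1$ and $c_r(L)\le C^r$ for all $r$. If $\lambda\to\omega$ within $\Lambda(L)$ and $n=|\lambda|$, then
\[
m_\lambda=e^{o(n)}\qquad\text{and}\qquad n^{-1}\log(m_\lambda d_\lambda)\to H(\omega).
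\]
\end{proposition}

\begin{proof}
By Lemma~\ref{lower}, $H(\omega)\le\log C$. Thus $\sum\theta_i=1$ and $\sum\eta(\theta_i)<\infty$, in the notation of \S\ref{s:strip}. Strip $\lambda$ for $s$ steps. If the list $(\theta_i)$ is finite, $s$ is its length. Otherwise $s$ tends to infinity with $n$, slowly enough that all $n_i$ with $i\leq s$ are positive and
\[
\sum_{i\le s}\bigl(|n_i/n-\theta_i|+|\eta(n_i/n)-\eta(\theta_i)|\bigr)\to0 .
\]
Then $y=o(n)$. A multinomial coefficient with lower entries $t_i$ of sum at most $n$ is at most $\prod_i e^{n\eta(t_i/n)}$. So the coefficient in \eqref{pieri} is at most $e^{nH(\omega)+o(n)}$. By \eqref{pieri} and Lemma~\ref{lower}, it suffices to prove that $\dim\pi P_n(L)\le e^{o(n)}$.

Fix integers $k\ge1$ and $\ell\ge2$, independent of $n$. Call a set heavy if it meets $Y$ or has at least $\ell$ elements. Teeth then have degree less than $\ell$ and do not involve $Y$. A base is either a variable of $Y$, or a monomial of degree in $[\ell,2\ell)$ that does not involve $Y$. So a comb monomial has at most $y+n/\ell$ combs.

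Give the variables of $X_i$ the \emph{colour} $\min(i,k+1)$. The \emph{type} of a monomial not involving $Y$ is the bracketed word obtained by replacing its variables by their colours. The number $D$ of possible types of degree less than $2\ell$ depends only on $k$ and $\ell$. Order these types. By Lemma~\ref{comb}, $P_n$ is spanned by the comb monomials in which the teeth of each comb are sorted by type.

The \emph{description} of such a comb consists of two items. The first is its base, if that is a variable of $Y$, and the type of its base otherwise. The second is the vector in $\mathbb Z_{\ge0}^D$ counting its teeth of each type. The \emph{pattern} of a comb monomial is the multiset of the descriptions of its combs.

There are at most $e^{o(n)}$ patterns. Indeed, the vectors of the combs based in $Y$ can be chosen in at most $\binom{n+Dy}{Dy}=e^{o(n)}$ ways. For the other combs there are at most $D(j+1)^D$ descriptions of degree $j$. For any $0<t<1$, the number of multisets of such descriptions of total degree at most $n$ is therefore at most
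\[
t^{-n}\prod_{j\ge1}(1-t^j)^{-D(j+1)^D}.
\]
The product converges, and $t$ can be taken arbitrarily close to $1$.

For each pattern fix an ordering of its members, and list the combs $g_1,\dots,g_r$ accordingly. This only changes the outer monomial $f$. \emph{Refine} the pattern by specifying, for each position of colour $k+1$, which of the sets $X_{k+1},\dots,X_s$ its variable belongs to. The number of refinements is a multinomial coefficient, and is at most
\[
e^{\,n\sum_{i>k}\eta(\theta_i)+o(n)} .
\]

Two tuples $(g_1,\dots,g_r)$ with the same refined pattern differ by some $\sigma\in\prod_i\Sym(X_i)$, and $\pi\sigma=\pm\pi$. So one tuple for each refined pattern suffices to span $\pi P_n(L)$. For a fixed tuple, the map $f\mapsto\pi f(g_1,\dots,g_r)\in P_n(L)$ factors through $P_r(L)$, which has dimension at most $C^{y+n/\ell}$. Altogether,
\[
\limsup n^{-1}\log\dim\pi P_n(L)\le\sum_{i>k}\eta(\theta_i)+\frac{\log C}{\ell}.
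\]
The left side does not depend on $k$ or $\ell$. Letting both tend to infinity completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
If $L$ is nilpotent, then $\exp(L)=0$. Assume that it is not. Lemma~\ref{LieP} and Proposition~\ref{descent} give (a), together with
\begin{equation}\label{low}
\liminf n^{-1}\log c_n(L)\ge H(\omega)\qquad\text{for all }\omega\in\Omega(L).
\end{equation}
If $(0,0)\in\Omega(L)$, then $c_n(L)^{1/n}\to\infty$ because $H(0,0)=\infty$, and we are done.

Otherwise $c_n(L)$ is exponentially bounded by Lemma~\ref{bounded}. For each $n$ choose $\lambda\vdash n$ maximizing $m_\lambda d_\lambda$. There are $e^{o(n)}$ partitions of $n$, so $c_n(L)=m_\lambda d_\lambda e^{o(n)}$. Pass to a subsequence along which $n^{-1}\log c_n(L)$ tends to its upper limit and $\lambda$ converges to some $\omega_0\in\Omega(L)$. By Proposition~\ref{upper}, this upper limit equals $H(\omega_0)$. With \eqref{low}, this proves that the limit exists and satisfies (b).

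The same subsequence argument, with $\lambda$ chosen to maximize $m_\lambda$, shows that the colength is $e^{o(n)}$. This completes (c).
\end{proof}

\section{Integrality: proof of Theorem \ref{B}}

Extension of scalars preserves the codimensions and the hypothesis, so let $F$ be algebraically closed. We may assume that $L$ is not nilpotent. Let $N^q=0$. A monomial evaluates to zero whenever $q$ disjoint submonomials take values in $N$.

Write $\mathfrak s=\mathfrak s_1\oplus\dots\oplus\mathfrak s_k$ with each $\mathfrak s_i$ simple. Let $L_0,L_1,\dots,L_k$ be the preimages in $L$ of $\mathfrak a,\mathfrak s_1,\dots,\mathfrak s_k$. These are ideals, with
\[
[L_0,L]\subseteq N,\qquad L_i\cap L_j=N\quad(i\neq j).
\]
Fix a basis $B_0\sqcup\dots\sqcup B_k$ of $L$, where $B_0$ is a basis of $L_0$ and, for $i\ge1$, $B_i$ lifts a basis of $\mathfrak s_i$.

\subsection*{Step 1: the number of rows is bounded}
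We claim that a multilinear polynomial alternating in a set $X$ of $3q$ variables vanishes whenever these variables take values in $L_0$. Suppose not, and fix an evaluation showing this. Let $\phi(f)$ be the value of the alternation of $f$ over $X$. Call a set heavy if it meets $X$ and has at least two elements, and take $T$ from Lemma~\ref{comb}.

In each term of the alternation of $T$, every comb has its value in $N$. So there are fewer than $q$ combs. A light monomial meeting $X$ is a single variable, so a base contains at most two variables of $X$. No comb has two teeth in $X$, since interchanging them would both preserve and negate $\phi(T)$. Thus $|X|\le3(q-1)$, a contradiction.

Evaluating on the basis, we see that every multilinear polynomial alternating in $K=\dim\mathfrak s+3q$ variables is an identity. Hence every $\lambda\in\Lambda(L)$ has fewer than $K$ rows. Every $(\alpha,\beta)\in\Omega(L)$ therefore has $\beta=0$, $\sum\alpha_i=1$, and fewer than $K$ nonzero $\alpha_i$.

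Let $d$ be the largest number of nonzero $\alpha_i$ that occurs. Theorem~\ref{A}(b) gives $\exp(L)\le d$. We shall prove that $\exp(L)\ge d$.

\subsection*{Step 2: a non-identity with few extra variables}
For some $\delta>0$ and infinitely many $n$, there is $\lambda\in\Lambda_n(L)$ with $\lambda_d\ge\delta n$. Hence there is a multilinear non-identity of degree $n$ that is alternating in each of at least $\delta n$ disjoint sets of size $d$. Fix a nonzero evaluation of it on the basis.

For each alternating set, record the vector $(b_0,\dots,b_k)$, where $b_i$ is the number of its values in $B_i$. By alternation, $b_i\le\dim\mathfrak s_i$ for $i\ge1$. After decreasing $\delta$ and passing to a subsequence, we can select at least $\delta n$ sets with the same vector, and this vector does not depend on $n$. Put
\[
I=\{i\ge1:b_i>0\},\qquad D_0=b_0,\qquad D_i=\dim\mathfrak s_i\ \ (i\in I),\qquad D=D_0+\sum_{i\in I}D_i .
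\]
Then $D\ge d$.

As in \cite{GRZ,RZ}, we use Razmyslov's central polynomials \cite[Theorem 12.1]{R}. For a finite-dimensional simple Lie algebra $\mathfrak g$ over $F$, there is a multilinear associative polynomial whose variables form several alternating sets of size $\dim\mathfrak g$, and which takes the value $\mathrm{id}_{\mathfrak g}$ on suitable elements of $\operatorname{ad}\mathfrak g$.

Multiplying copies of these polynomials, we find a positive integer $u_0$ with the following property. For every positive multiple $u$ of $u_0$ and every $i\in I$, there is a multilinear Lie polynomial $\Theta_{i,u}(x;\mathbf y)$ in which $\mathbf y$ consists of $u$ alternating sets of size $D_i$. For suitable values of $\mathbf y$ in $\mathfrak s_i$, it satisfies
\begin{equation}\label{theta}
\Theta_{i,u}(x;\mathbf y)=x\qquad\text{for all }x\in\mathfrak s_i .
\end{equation}

Fix an integer $Q>4q$. Let $t=Qu$, where $u$ is a multiple of $u_0$ chosen so that $t\sim\delta n/2$. For large $n$ in our subsequence, we construct a multilinear polynomial $w$ and a nonzero evaluation of it such that the variables of $w$ consist of:
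\begin{itemize}
\item $t$ alternating sets of size $D_0$, with values in $L_0$;
\item for each $i\in I$, exactly $Q+q$ \emph{marked} variables with values in $L_i$;
\item $o(t)$ other variables.
\end{itemize}

In each selected set, the variables with values in $B_0$ form a set of size $D_0$, possibly empty. Call these sets and their variables \emph{red}. Let $\phi(f)$ be the value, under our evaluation, of the alternation of $f$ over all red sets. Then $\phi\ne0$. Take $T$ from Lemma~\ref{comb} with the standard choice.

In every term of the alternation, a submonomial of degree at least two containing a red variable has its value in $N$. So fewer than $q$ of the bases and teeth of degree at least two contain red variables. Hence all but at most $2q\ell$ red sets consist entirely of variables that are themselves teeth. \emph{Retain} $t$ such sets. By \eqref{Z}, for each $i\in I$ we can mark $Q+q$ variables outside $Z$ that have values in $B_i$.

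Leave unchanged the short combs that contain a marked variable. In every other comb, the base contains neither marked nor retained variables. In each such comb, move to the end all teeth containing a marked or retained variable, and replace the initial submonomial preceding those teeth by a new variable. Let $w$ be the resulting monomial, alternated over the retained sets.

The nonzero element $\phi(T)$ is a signed sum of values of $w$ in which the marked and retained variables keep their original values. So one of these values is nonzero. The number of other variables of $w$ is at most $n/\ell+O(\ell^2)=o(t)$, as required.

\subsection*{Step 3: inserting central polynomials}
Vary the values of the marked variables within their ideals $L_i$, keeping all other values fixed. Among such evaluations with $w\ne0$, choose one with as many marked values in $N$ as possible. Fewer than $q$ of them lie in $N$. So for each $i\in I$ we can choose $Q$ marked variables with values in $L_i\setminus N$. Call them \emph{active}. By multilinearity and maximality, adding elements of $N$ to the values of the active variables does not change the value of $w$.

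For each $i\in I$ and each active variable $x$ belonging to $L_i$, substitute $\Theta_{i,u}(x;\mathbf y)$ for $x$, with fresh variables $\mathbf y$ each time. Let $X_i$ be the set of new variables introduced for $i$, let $X_0$ be the union of the retained sets, and put $X=X_0\sqcup\bigsqcup_{i\in I}X_i$. Each $X_i$ consists of $t$ alternating sets of size $D_i$, so $|X|=Dt$. If $D_0=0$, we omit the index $0$ from now on.

The new polynomial has degree $n'=Dt+o(t)$. Fixing the variables outside $X$ at their chosen values gives a multilinear map $G:L^X\to L$. The $\Sym(X)$-module $W$ generated by $G$ is a subquotient of $P_{n'}(L)$.

A \emph{colouring} is a map $c:X\to\{0\}\cup I$ taking each value $i$ exactly $tD_i$ times. Write $G|_c$ for the restriction of $G$ to $\prod_{x\in X}L_{c(x)}$. Let $c^\circ$ be the colouring equal to $i$ on $X_i$. Lifting the values in \eqref{theta} to $L_i$ changes the active values only by elements of $N$. Hence $G|_{c^\circ}\ne0$.

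Let $M$ be the $\prod_i\Sym(X_i)$-module generated by $G|_{c^\circ}$, and let $\bigotimes_iV_{\mu^i}$ be an irreducible quotient of $M$. Each $\mu^i\vdash tD_i$ has fewer than $K$ rows by \eqref{branch}. It has at most $t$ columns by Pieri's rule, because the generator is alternating in $t$ sets that cover $X_i$. So every limit shape of the $\mu^i$ has all coordinates at most $1/D_i$, and hence has entropy at least $\log D_i$. Lemma~\ref{lower} gives
\begin{equation}\label{M}
\dim M\ge e^{-o(t)}\prod_iD_i^{tD_i}.
\end{equation}

\subsection*{Step 4: counting independent translates}
Suppose that $G|_c\ne0$. If a copy of $\Theta_{i,u}$ contains a variable of $X$ of colour $j\ne i$, its value lies in $L_i\cap L_j=N$. So fewer than $q$ copies contain such a variable. Thus $c$ differs from $c^\circ$ in at most $quD$ places outside $X_0$. The two colourings use the colour $0$ equally often, so they also differ in at most $quD$ places inside $X_0$. Their Hamming distance is therefore at most $\varepsilon|X|$, where $\varepsilon=2q/Q<1/2$.

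We now use the Gilbert--Varshamov packing argument. A Hamming ball of radius $\varepsilon|X|$ contains at most $e^{\psi(\varepsilon)|X|}$ colourings, where
\[
\psi(\varepsilon)=\eta(\varepsilon)+\eta(1-\varepsilon)+\varepsilon\log(k+1).
\]
Hence a maximal set $\mathcal C$ of colourings at pairwise distances greater than $\varepsilon|X|$ satisfies
\begin{equation}\label{code}
|\mathcal C|\ge\frac{(Dt)!}{\prod_i(D_it)!}\,e^{-\psi(\varepsilon)Dt}.
\end{equation}

For $c\in\mathcal C$, let $W_c\subseteq W$ be the span of the translates of $G$ by the permutations that carry $c^\circ$ to $c$. The restriction of $W_c$ to the colouring $c$ has dimension $\dim M$. Its restriction to any other member of $\mathcal C$ is zero. Therefore $\dim W\ge|\mathcal C|\dim M$. By \eqref{M}, \eqref{code} and Stirling's formula,
\[
c_{n'}(L)\ge D^{Dt}e^{-\psi(\varepsilon)Dt-o(t)} .
\]
Since $n'\sim Dt$ and the exponent exists, $\exp(L)\ge De^{-\psi(\varepsilon)}$. Letting $Q\to\infty$ gives $\exp(L)\ge D\ge d$. Hence $\exp(L)=d$. \qed

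\section{Finite-dimensional algebras: proof of Theorem \ref{C}}

Let $\dim A=d$. We may assume that $A$ is not nilpotent. The unital algebra generated by the left and right multiplications of $A$ has dimension at most $d^2$. It is therefore spanned by the products of at most $d^2$ multiplications.

We verify property (P). Given $\lambda\in\Lambda_n(A)$, choose any monomial $T$ with $v=E_\lambda T\ne0$ in $P_n(A)$. Put $\ell=\lceil n^{1/4}\rceil$ and call a submonomial heavy if its degree is at least $\ell$.

There are at most $n/\ell$ minimal heavy submonomials, each of degree less than $2\ell$. Hence fewer than $n/\ell$ submonomials are products of two heavy factors. The remaining heavy submonomials form at most $2n/\ell$ chains. Each chain is a succession of left or right multiplications by light monomials, applied to a submonomial of one of the first two kinds.

Cut each chain into consecutive segments so that the light factors of each segment involve fewer than $2\ell$ variables, and at least $\ell$ variables except in the last segment of the chain. There are at most $3n/\ell$ segments in all. As blocks take the sets of variables of the segments and of the minimal heavy submonomials.

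Let $S$ be a union of blocks with $E^S_\mu v\ne0$, and fix a nonzero evaluation of $E^S_\mu T$. Each segment outside $S$ becomes an operator in the multiplication algebra, and this operator is the same in all terms of $E^S_\mu T$. By linearity, we can replace each such segment by at most $d^2$ multiplications by new variables and still have a non-identity. We also replace each minimal heavy submonomial outside $S$ by a new variable.

This gives a non-identity $E^S_\mu T''$ with at most $(3d^2+1)n/\ell$ variables outside $S$. By \eqref{branch}, property (P) holds. Proposition~\ref{descent} now gives statement (a) and the bound \eqref{low} for $A$.

Finally, $P_n(A)$ embeds in $\operatorname{Hom}(A^{\otimes n},A)$. By Schur--Weyl duality, every $\lambda\in\Lambda_n(A)$ has at most $d$ rows, and $m_\lambda$ is bounded by a polynomial in $n$. By \eqref{hook}, $d_\lambda\le\prod_{i\le d}e^{n\eta(\lambda_i/n)}$. Hence $\limsup n^{-1}\log(m_\lambda d_\lambda)\le H(\omega)$ whenever $\lambda\to\omega$ within $\Lambda(A)$. The subsequence argument in the proof of Theorem~\ref{A} now shows that $\exp(A)$ exists and satisfies (b). \qed

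\end{document}
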